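\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\P{\mathbb{P}}
\def\O{\mathcal{O}}
\def\Y{\mathcal{Y}}
\def\D{\mathcal{D}}
\def\E{\mathcal{E}}
\def\G{\mathcal{G}}
\def\T{\mathcal{T}}
\def\N{\mathcal{N}}
\def\m{\mathfrak{m}}
\def\Fr{\mathrm{Fr}}
\def\End{\mathrm{End}}
\def\Hom{\mathrm{Hom}}
\def\Aut{\mathrm{Aut}}
\def\str{\mathrm{str}}
\def\qed{$\hfill\diamondsuit$}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem*{conj}{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\title{Counting Local Systems on Varieties of Arbitrary Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $U$ be a smooth variety over a finite field of odd characteristic, with a normal crossings compactification that lifts to the Witt vectors. Let $\Gamma$ be a finite group acting on $U$ and its compactification; the action need not lift. We prove that the number of irreducible $\ell$-adic local systems of rank $n$ on $[U/\Gamma]$, unipotent at infinity and fixed by the $m$-th power of Frobenius, has the form $\sum a_i\beta_i^m$, with integers $a_i$ and algebraic integers $\beta_i$. The rank and the dimension are arbitrary. For the projective line with marked points, these numbers count cuspidal generators of a Hall algebra. In higher dimension no automorphic interpretation is known, and we use $p$-adic dynamics instead.
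\end{abstract}

\maketitle

\paragraph{\textbf{Introduction.}} Kapranov \cite{Kap} described the Hall algebra of a curve over a finite field in terms of automorphic forms. Schiffmann \cite{S1} took up the case of weighted projective lines, and found the relations of a quantum loop algebra among line bundles and torsion sheaves. The rest of the Hall algebra is generated by cusp forms (see \cite{KSV}). The paper \cite{S1} ends with analogues of Kac's counting conjectures, and the problem of counting the cuspidal generators is a main theme of \cite{S2}. By Lafforgue's theorem \cite{Laf}, it is the problem of counting the irreducible $\ell$-adic local systems which have unipotent monodromy at the marked points and are fixed by Frobenius.

\medskip

Drinfeld \cite{Dr1} counted the unramified local systems of rank two on a curve. As the ground field grows, his answer behaves like a Lefschetz fixed point formula. Deligne \cite{D2} conjectured that this persists in every rank and with ramification. The published cases include principal unipotent monodromy at two or more points \cite{DF}, generic semisimple monodromy (Arinkin, see \cite{D2}, and \cite{Y3}), and all tame monodromies in rank two \cite{Y2}. Yu \cite{Y1} settled the unramified case in every rank. All these proofs count automorphic forms.

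\medskip

The question makes sense in any dimension, because Deligne proved that the sets to be counted are still finite \cite{EK}. But there is then no Hall algebra or space of automorphic forms to which a trace formula could be applied. To our knowledge, no general formula was known for varieties of dimension at least two in rank at least two.

\medskip

Our main result (Theorem~3.1) is a Lefschetz formula in every rank and every dimension. It applies to the reduction of any smooth variety over a number field at almost all primes. It also applies to quotients by finite groups whose action does not lift. It therefore allows wild ramification, and some varieties that do not lift to characteristic zero.

\medskip

The proof follows the pattern of Dwork's proof of the rationality of zeta functions \cite{Dw}. Frobenius pullback defines an endomorphism $F$ of a compact $p$-adic domain in the moduli space of connections on a lift, and $F$ maps this domain into its interior. We prove a fixed point formula for such maps on singular spaces. The theory of weights implies that every periodic point contributes exactly $1$. The zeta function of $F$ is then $p$-adically meromorphic, hence rational.

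\medskip

The idea of explaining Drinfeld's formula by a Frobenius map on a moduli space of connections is due to Deligne \cite{D2}; see also Kontsevich \cite{Ko}. Frobenius pullback on such spaces is used by Esnault and Groechenig \cite{EG}. Oh and Shimizu \cite{OS} construct moduli stacks of isocrystals on liftable proper varieties and count the fixed points in rank one. Our fixed point formula is a rigid analytic form of that of Atiyah and Bott \cite{AB}, and the use of Hochschild homology to prove such formulas goes back to Lunts \cite{Lu}, among others.

\medskip

We do not prove that the $\beta_i$ are Weil numbers, and we do not remove the lifting hypothesis. These questions are stated in Section~7.

\section{Local systems and connections}

\paragraph{\textbf{1.1.}} Let $k=\mathbb{F}_q$ have characteristic $p>2$, and put $k_m=\mathbb{F}_{q^m}$ and $W=W(k)$. A bar denotes base change to $\bar k$.

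A \emph{liftable pair} $(Y,D)$ is the special fibre of a pair $(\Y,\D)$ of the following kind. The scheme $\Y$ is smooth and projective over $W$, with geometrically connected fibres of positive dimension, and $\D$ is a relative strict normal crossings divisor, possibly empty. We fix such a lift and put $U=Y\setminus D$. A smooth projective geometrically connected curve with a reduced divisor is always a liftable pair.

A \emph{morphism of pairs} $(Y',D')\to(Y,D)$ is a $k$-morphism $Y'\to Y$ sending $U'$ into $U$. It is not required to lift. The $q$-power Frobenius $\Fr$ is an example.

A sequence $(N_m)_{m\ge1}$ is \emph{Lefschetz} if there are finitely many integers $a_i$ and algebraic integers $\beta_i$ such that
$$N_m=\sum_i a_i\beta_i^m\qquad\text{for all }m\geq1.$$

\medskip
\paragraph{\textbf{1.2.}} Fix a prime $\ell\neq p$. A \emph{local system} is a lisse $\overline{\Q}_\ell$-sheaf on $\overline U$. Following Kedlaya, we call it \emph{docile} if it is tamely ramified along $D$ with unipotent local monodromy. It is \emph{periodic} if its isomorphism class is fixed by a power of $\Fr^*$.

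\medskip
\paragraph{\textbf{1.3.}} Choose $\lambda$ with $\lambda^3=p$, and put $O=W[\lambda]$ and $K=O[1/p]$. We replace $K$ by a finite extension whenever convenient, and we fix an isomorphism $\iota:\overline K\simeq\mathbb{C}$.

A \emph{connection} is a vector bundle $E$ on $\Y_{\overline K}$ with an integrable connection $\nabla$ that has logarithmic poles and nilpotent residues along $\D$. By \cite{D1}, connections are equivalent to local systems on the complex variety $(\Y\setminus\D)(\mathbb{C})$ with unipotent monodromy at infinity. Logarithmic de Rham cohomology $H^*_{dR}$ computes their Betti cohomology.

The rational Chern classes of a connection vanish \cite[Appendix B]{EV}. So a connection of rank $n$ has Hilbert polynomial $n\chi$, where $\chi$ is that of $\O_\Y$, and it is Gieseker semistable as a module with connection. Conversely, consider a torsion-free sheaf with an integrable logarithmic connection, nilpotent residues at the generic points of $\D$, and Hilbert polynomial $n\chi$. Its reflexive hull is Deligne's canonical extension, which has the same Hilbert polynomial. So the sheaf is locally free.

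A \emph{family} over an affinoid $K$-algebra $A$ is a vector bundle on $\Y_A$ with an integrable $A$-linear logarithmic connection, with no condition on the residues. It is \emph{integral} if it has a \emph{lattice}. By this we mean a coherent model $\E$ on $\Y_{A_0}$ stable under $\lambda\nabla$, where $A_0\subset A$ is a ring of definition topologically of finite type.

Subquotients of integral connections are integral. So are extensions: divide a lattice of the subobject by a large power of $p$. Hence every deformation of an integral connection over an Artinian $K$-algebra is integral.

\medskip
\paragraph{\textbf{1.4.}} We use the following results on isocrystals with coefficients in $\overline K$.
\begin{enumerate}
\item[(I1)] The connections which are convergent on the tube of $U$ are equivalent to the docile overconvergent isocrystals on $U$ \cite[\S6.4]{Ke1}. A connection is convergent if, locally on that tube, it is isomorphic to its pullback under a lift of a power of $\Fr$ \cite[\S8.3]{LS}.
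\item[(I2)] Fix an isomorphism $\overline{\Q}_\ell\simeq\overline K$. On $U_{k_m}$, irreducible lisse sheaves and irreducible overconvergent $F$-isocrystals with determinant of finite order correspond bijectively. Corresponding objects (\emph{companions}) have the same Frobenius polynomials at all closed points, and one is docile if and only if the other is. On both sides, every irreducible object has a constant twist with determinant of finite order, and semisimple objects are determined by their Frobenius polynomials. See \cite{Laf,Ab,AE,Ke3,Ke4}.
\item[(I3)] On a curve, an irreducible overconvergent $F$-isocrystal with determinant of finite order is pure of weight $0$ \cite{Ab}. For a pure object of weight $0$, the weights of $H^1_c$ are at most $1$ and those of $H^1$ are at least $1$ \cite{Ke2}. The $L$-function is computed by $H^*_c$ \cite{ELS}. For a docile object, rigid cohomology is logarithmic de Rham cohomology \cite{BC}.
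\end{enumerate}
The existence of crystalline companions in dimension greater than one is proved in the preprint \cite{Ke4}. We need it only to deduce Theorem~3.1 from Theorem~3.2.

\section{Moduli spaces}

\paragraph{\textbf{2.1.}} Consider coherent sheaves on the fibres of $\Y_O$ with an integrable logarithmic $\lambda$-connection. On the generic fibre these have the form $(E,\lambda\nabla)$. On the special fibre they are Higgs sheaves. Fix a rank $n$. The following facts are due to Simpson \cite{Si} and Langer \cite[\S1, \S5]{La}.
\begin{enumerate}
\item[(M1)] The Gieseker semistable objects with Hilbert polynomial $n\chi$ have a quasi-projective coarse moduli scheme $\mathbf M$ over $O$. It is a GIT quotient $\pi:Q\to\mathbf M$, where the quotient stack of $Q$ is the moduli stack. The map $\pi$ is universally submersive \cite[Theorem 5.3.1]{Al}.
\item[(M2)] (Langton's theorem.) Over a discrete valuation ring, a flat family with torsion-free fibres and semistable generic fibre can be modified along the closed fibre so as to become semistable.
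\item[(M3)] (Luna's theorem.) Let $x\in\mathbf M(K)$ be the class of a direct sum $E$ of absolutely simple connections. The deformation functor of $(E,\nabla)$, with arbitrary residues, has an $\Aut(E)$-equivariant hull $R$ with tangent space $H^1_{dR}(\End\,E)$, and $\widehat\O_{\mathbf M,x}=R^{\Aut(E)}$.
\end{enumerate}

The residues are nilpotent on a closed subset of $\mathbf M_K$. Let $M\subset\mathbf M$ be its closure, with the reduced structure. By Section~1.3, $M(\overline K)$ is the set of semisimple connections of rank $n$, and a connection maps to its semisimplification.

Let $\N\subset M_k$ be the closed subset where the Higgs field is nilpotent. It is proper over $k$. Indeed, over the fraction field of a discrete valuation ring, any coherent model of a nilpotent Higgs sheaf generates a coherent model stable under the Higgs field. We take its reflexive hull and apply (M2).

\medskip
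\paragraph{\textbf{2.2.}} Let $\overline M$ be the closure of $M$ in a projective space over $O$, and let
$$X=X_n(\Y,\D)\subset\overline M_K^{\,an}$$
be the generic fibre of the $p$-adic completion of $M$. It is a reduced, compact, strictly analytic domain. Let $]\N[\;\subset X$ be the set of points that reduce into $\N$. As $\N$ is proper, it is closed in $\overline M_k$. So $]\N[$ is open in the Berkovich space $\overline M_K^{\,an}$.

\begin{lem}
i) There is a proper surjection $\widetilde M\to M$, with $\widetilde M$ reduced, that lifts to $Q$ locally for the Zariski topology on $\widetilde M$.

ii) $X(\overline K)$ is the set of integral semisimple connections of rank $n$.
\end{lem}
\noindent\textit{Proof.} Statement i) holds for any universally submersive morphism of finite type to a Noetherian scheme \cite[\S3]{Ry}. A point of $X(\overline K)$ lifts to an integral point of $\widetilde M$, hence of $Q$. So it is the semisimplification of an integral connection, and is itself integral. Conversely, the reflexive hull of a lattice is a lattice with torsion-free special fibre, and (M2) turns it into an integral point of $M$.\qed

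\section{Main theorems}

\paragraph{\textbf{3.1.}} Let $(Y,D)$ be a liftable pair and let $\Gamma$ be a finite group acting on it by $k$-automorphisms. The order of $\Gamma$ may be divisible by $p$, and the action need not lift. Let $\mathcal L_n$ be the set of isomorphism classes of $\Gamma$-equivariant docile local systems of rank $n$ on $\overline U$ that are irreducible as equivariant objects. Pullback by $\Fr$ permutes $\mathcal L_n$.

\begin{theo}
The sequence $N_m=\#\{L\in\mathcal L_n\;|\;\Fr^{m*}L\simeq L\}$ is Lefschetz. This remains true if, for finitely many representations $V_j$ of $GL_n$, we also prescribe the dimensions of the spaces $H^0(\overline U,V_j(L))^\Gamma$.
\end{theo}

When $\Gamma=1$ and $D=\emptyset$, this counts all irreducible local systems on a liftable smooth projective variety. When $\Gamma$ acts freely on $U$, it counts the local systems on $U/\Gamma$ whose ramification, possibly wild, becomes unipotent on the cover $U$. The extra conditions allow us, for example, to count symplectic local systems, or those with trivial determinant.

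\begin{cor}
Either $\mathcal L_n$ has only finitely many periodic elements, or $\limsup_m N_m^{1/m}>1$.
\end{cor}
\noindent\textit{Proof.} We may take the $\beta_i$ distinct and the $a_i$ nonzero. Then the upper limit is $\max|\beta_i|$. If it is at most $1$, then $N_m$ is bounded, and the increasing sequence of fixed sets of $\Fr^{m!}$ stabilizes.\qed

\medskip
\paragraph{\textbf{3.2.}} In Section~5 we construct an endomorphism $F$ of $X_n(\Y,\D)$ that acts on points by Frobenius pullback. Theorem~3.1 will follow from the next result.

\begin{theo}
Let $\mathbf X$ be a finite product of spaces $X_{n_j}(\Y_j,\D_j)$, with the diagonal action of $F$. Let $Z_0\subset\mathbf X$ be a closed analytic subset whose set of periodic points is stable under $F$. Then the number of fixed points of $F^m$ in $Z_0(\overline K)$ is a Lefschetz sequence.
\end{theo}

\paragraph{\textbf{3.3.}} The analytic input is a general statement. Let $Z$ be a quasi-compact separated rigid space over $K$ with a locally closed immersion into $\P=\P^r$. It may be singular. For affinoids we write $U\Subset V$ if some closed embedding of $V$ into a unit polydisc sends $U$ into a polydisc of smaller radius.

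An endomorphism $F$ of $Z$ is \emph{compact} if there are a finite affinoid covering $(V_i)$ of $Z$ and affinoid subdomains $U_i\Subset V_i$, possibly empty, such that $F(Z)\subset\bigcup U_i$. A fixed point $x\in Z(\overline K)$ of $F$ is \emph{positive} if every eigenvalue $\alpha$ of $F^*$ on $\m_x/\m_x^2$ satisfies $|\iota\alpha|>1$.

\begin{theo}
Suppose that $F$ is compact and that all fixed points of all its iterates are positive. Then the number $N_m$ of fixed points of $F^m$ in $Z(\overline K)$ is finite, and $\exp\sum_{m\ge1}N_mt^m/m$ is a quotient of two $p$-adic entire functions.
\end{theo}

Theorem~3.3 is proved in Section~4, and Theorems~3.1 and~3.2 in Section~6.

\section{A fixed point formula}

\paragraph{\textbf{4.1.}} We recall some facts from \cite{Se}. Every closed subspace of a Banach space over $K$ has a closed complement. A completely continuous endomorphism $T$ has a trace and an entire Fredholm determinant
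$$\det(1-tT)=\exp\Big(-\sum_{m\geq 1}\mathrm{tr}(T^m)\,t^m/m\Big).$$
Also $\mathrm{tr}(TT')=\mathrm{tr}(T'T)$ if one factor is completely continuous and the other is continuous.

These facts have two consequences for bounded complexes of Banach spaces. A continuous quasi-isomorphism is a homotopy equivalence. And if the cohomology is finite-dimensional, the supertrace of a completely continuous chain endomorphism can be computed on cohomology.

\medskip
\paragraph{\textbf{4.2.}} Let $F$ be compact, and put $\mathfrak V=(V_i)$ and $\mathfrak U=(U_i)$. Choose a finite affinoid covering $\mathfrak W$ of $Z$ refining both $\mathfrak V$ and $F^{-1}\mathfrak U$. Let $\G$ be a coherent sheaf with a map $u:F^*\G\to\G$. The alternating \v Cech complexes are bounded complexes of Banach spaces, related by continuous maps
$$C(\mathfrak V,\G)\xrightarrow{\ \rho\ }C(\mathfrak U,\G)\xrightarrow{\ u\ }C(\mathfrak W,\G)\xleftarrow{\ s\ }C(\mathfrak V,\G).$$
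The restriction $\rho$ is completely continuous \cite{Ki}. The refinement map $s$ is a quasi-isomorphism, so it has a homotopy inverse $s'$. Set
$$T=s'u\rho,\qquad L(\G,u)=\str(T).$$

Changing $s'u$ by a continuous homotopy does not change $\str(T)$. Pullbacks of \v Cech cochains compose up to continuous homotopy. Therefore $\str(T^m)$ is the number attached in the same way to $F^m$ and the $m$-th iterate of $u$.

Now let $P$ be a bounded complex of vector bundles on $\P$, and let $a:F^*P\to P$ be a morphism in the derived category of $Z$. (We omit restriction to $Z$ from the notation.) We represent $a$ by a \v Cech cocycle on $\mathfrak W$. Using the cup product with this cocycle, we define $L(\G\otimes P,u\otimes a)$ by the same recipe.

\medskip
\paragraph{\textbf{4.3.}} Assume that all fixed points of $F$ are positive. As $1$ is not an eigenvalue on any cotangent space, the fixed subspace is reduced of dimension zero. It is closed in $Z$, hence finite. After enlarging $K$, its points and their eigenvalues are defined over $K$.

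\begin{lem}
There are constants $c_x(\G,u)\in K$, indexed by the fixed points, such that for all $(P,a)$,
$$L(\G\otimes P,u\otimes a)=\sum_x c_x(\G,u)\,\str(a\,|\,P_x),$$
where $P_x$ is the fibre of $P$ at $x$.
\end{lem}
\noindent\textit{Proof.} Put $\T=\O\oplus\O(1)\oplus\cdots\oplus\O(r)$, $\Lambda=\End(\T)$ and $\Lambda^e=\Lambda\otimes\Lambda^{op}$. By Beilinson's theorem \cite{Be}, we may assume that the terms of $P$ are sums of summands of $\T$. Moreover $\Lambda$ has a finite resolution by projective bimodules, and evaluation induces an isomorphism
\begin{equation}\label{diag}
\Lambda\otimes^L_{\Lambda^e}(\T^\vee\boxtimes\T)\simeq\O_\Delta
\end{equation}
on $\P\times\P$.

For a complex $B$ of $\Lambda$-bimodules, put $HH(B)=H^0(\Lambda\otimes^L_{\Lambda^e}B)$. Let $B(P)$ be the complex obtained from $\End^\bullet(P)$ by replacing each $\Hom(\O(i),\O(j))$ with the corresponding summand of $B$. Then $B(P)=\Pi\otimes_{\Lambda^e}B$, where $\Pi$ is a bounded complex of projective bimodules with an evaluation map to $\Lambda$. This gives a map
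$$\mathrm{ch}_P:H^0(B(P))\to HH(B)$$
which is natural in $B$. A map of complexes $\tau:B\to K$ that kills $[\Lambda,B]$ induces a linear form on $HH(B)$. Its value on $\mathrm{ch}_P(a)$ is the alternating sum of the values of $\tau$ on the diagonal entries of $a$.

Take $B=C(\mathfrak W,\mathcal Hom(F^*\T,\T))$, so that $a\in H^0(B(P))$. By (\ref{diag}), $HH(B)$ is the zeroth hypercohomology of the derived pullback of $\O_\Delta$ under $(F,\mathrm{id}):Z\to\P\times\P$. The cohomology sheaves of this pullback lie in degrees $\leq0$ and are supported on the finite set of fixed points. The one in degree $0$ is the structure sheaf of the fixed subspace. Hence taking traces at the fixed points gives an isomorphism
$$HH(B)\simeq\bigoplus_x K,\qquad \mathrm{ch}_P(a)\mapsto\big(\str(a\,|\,P_x)\big)_x.$$

Write $C_{\mathfrak U}=C(\mathfrak U,\G\otimes\T)$, and similarly for $\mathfrak V$ and $\mathfrak W$. There are maps of complexes of bimodules
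$$B\to\Hom(C_{\mathfrak U},C_{\mathfrak W})\xleftarrow{\ s\ }\Hom(C_{\mathfrak U},C_{\mathfrak V})\xrightarrow{\ \rho\ }\End_{cc}(C_{\mathfrak V}).$$
Here $\Hom$ denotes continuous maps and $\End_{cc}$ completely continuous ones. The first arrow is given by $u$ and the cup product. The second is a quasi-isomorphism, since $s$ is a homotopy equivalence. The supertrace on the last term is a map of complexes that kills commutators with $\Lambda$. We thus obtain a linear form on $HH(B)$. By naturality, its value on $\mathrm{ch}_P(a)$ is $L(\G\otimes P,u\otimes a)$. Its coordinates are the required constants.\qed

\medskip
\paragraph{\textbf{4.4.}} Let $\Omega^j$ be the sheaf of $j$-forms on $Z$, with $u$ the pullback of forms. It vanishes for $j>r$.

\begin{lem}
For every fixed point $x$ we have $\sum_j(-1)^jc_x(\Omega^j,u)=1$.
\end{lem}
\noindent\textit{Proof.} Let $\alpha_1,\dots,\alpha_e$ be the eigenvalues of $F^*$ on $\m_x/\m_x^2$. The homomorphism $\log|\iota(\cdot)|$ is positive on each of them. By approximation, there is a homomorphism $w$ from the group they generate to $\Z$ with all $w(\alpha_i)>0$.

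Decompose the Artinian quotients of $\widehat\O_x$ and $\widehat\Omega^j_x$ into generalized eigenspaces of $F^*$, and group these by the value of $w$. This gives multiplicative gradings
$$\widehat\O_x=\prod_{d\geq0}\O_d,\qquad\widehat\Omega^j_x=\prod_{d\geq0}\Omega^j_d.$$
The pieces are finite-dimensional, $\O_0=K$, and $\Omega^j_0=0$ for $j>0$. The de Rham differential preserves the grading.

Let $\xi$ be the derivation that multiplies $\O_d$ by $d$. By Cartan's formula, contraction with $\xi$ is a homotopy between $0$ and multiplication by $d$ on the complex $\Omega^\bullet_d$. So this complex is exact for $d>0$. Putting $H_j(t)=\sum_d\mathrm{tr}(F^*|\Omega^j_d)\,t^d$, we get
\begin{equation}\label{euler}
\sum_j(-1)^jH_j(t)=1.
\end{equation}

Let $P$ be a locally free resolution of the skyscraper sheaf at $x$ on $\P$. Over $\widehat\O_x$ it becomes the Koszul complex on $r$ generators $z_1,\dots,z_r$ of $\m_x$. After an invertible change of generators, we may assume that $z_1,\dots,z_e$ are homogeneous and give a basis of $\m_x/\m_x^2$, and that the others are zero. Write $F^*z_i=\sum_ja_{ij}z_j$ with homogeneous coefficients, taking $a_{ij}=0$ if $i>e$ or $j>e$.

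The exterior powers of $(a_{ij})$ define a morphism $a:F^*P\to P$ over $\widehat\O_x$. Since $P$ is acyclic away from $x$, this is the same as a morphism in the derived category of $Z$. Put
$$\delta(t)=\prod_{i=1}^e\big(1-\alpha_it^{w(\alpha_i)}\big).$$
Then $\str(a|P_x)=\delta(1)\neq0$, and the supertrace of $a$ at every other fixed point is zero.

The cohomology of $\Omega^j\otimes P$ is the Koszul homology of $\widehat\Omega^j_x$, which is finite-dimensional. The graded supertrace of $u\otimes a$ on it is therefore a polynomial in $t$. Computed on the graded Koszul complex itself, this polynomial is $H_j(t)\delta(t)$. So Lemma~4.1 gives
$$c_x(\Omega^j,u)\,\delta(1)=\big(H_j(t)\delta(t)\big)\big|_{t=1}.$$
Taking the alternating sum over $j$ and using (\ref{euler}) proves the lemma.\qed

\medskip
\paragraph{\textbf{4.5.}} We now prove Theorem~3.3. Let $T_j$ be the operator attached to $\Omega^j$ in Section~4.2. Apply Lemma~4.1, with $P=\O$ and $a=1$, and Lemma~4.2 to the compact map $F^m$. They give
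$$N_m=\sum_j(-1)^j\,\str(T_j^m).$$
Hence
$$\exp\sum_{m\geq1}N_m\frac{t^m}{m}=\prod_{i,j}\det\big(1-tT_j\,|\,C^i(\mathfrak V,\Omega^j)\big)^{(-1)^{i+j+1}}.$$
This is a finite product of entire functions and their inverses.\qed

\section{The Frobenius endomorphism}

\paragraph{\textbf{5.1.}} Let $f:(Y',D')\to(Y,D)$ be a morphism of liftable pairs. We first define $f^*$ on integral families.

Locally on $\Y$, choose \'etale coordinates $t_1,\dots,t_d$, some of which define the components of $\D$ while the others are units. Let $\theta_i$ be the action of $t_i\partial/\partial t_i$ through $\nabla$. Locally on the $p$-adic completions, $f$ has a lift $\tilde f$ such that each $\tilde f^*t_i$ is a unit times a monomial in the equations of $\D'$. Two such lifts satisfy $\tilde f_2^*t_i=(1+ph_i)\,\tilde f_1^*t_i$ for some functions $h_i$.

For a lattice $\E$, the usual Taylor series is
$$\tilde f_2^*\E\to\tilde f_1^*\E,\qquad 1\otimes e\mapsto\sum_{I}(ph)^I\otimes\binom{\theta}{I}e.$$
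The operator $\lambda^{|I|}I!\binom{\theta}{I}$ preserves $\E$. The element $(p/\lambda)^{|I|}/I!$ has $p$-adic valuation at least $|I|\big(\frac23-\frac1{p-1}\big)\geq|I|/6$. So the series converges. It is a horizontal isomorphism and satisfies the cocycle condition.

The sheaves $\tilde f^*\E$ therefore glue. By Grothendieck's existence theorem they define an integral family $f^*E$ on $\Y'$, which does not depend on the lattice. The functor $f^*$ is exact, and is compatible with tensor products, change of coefficients and composition of morphisms. It preserves nilpotence of residues. On convergent connections it is the pullback of isocrystals.

\begin{prop}
There is a unique morphism $X_n(\Y,\D)\to X_n(\Y',\D')$ sending a point $E$ to the semisimplification of $f^*E$.
\end{prop}
\noindent\textit{Proof.} Write $X,X'$ for the two spaces, and $\mathbf M',M'$ for the moduli schemes of the second pair. Uniqueness holds because $X$ is reduced.

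Let $\widetilde X$ be the generic fibre of the completion of the scheme $\widetilde M$ of Lemma~2.1. It is reduced, and is proper and surjective over $X$. It is covered by affinoids carrying integral families. Applying $f^*$ to these families gives maps to $M'^{\,an}_K$. These maps agree on points of the overlaps, so they glue. By Lemma~2.1, the resulting map sends rigid points into the compact domain $X'$. Rigid points are dense, so it lands in $X'$. Since $f^*$ is exact, it is constant on the fibres of $\widetilde X\to X$.

By the proper mapping theorem \cite{Ki}, the image of $\widetilde X$ in $X\times X'$ is a closed analytic subset $\Sigma$. We give it the reduced structure. The projection $\Sigma\to X$ is proper and bijective on $\overline K$-points, so it is a finite universal homeomorphism. We must show that it is an isomorphism. The completed local rings of $\Sigma$ are reduced, so it is enough to find a section over the formal neighbourhood of each rigid point $x$.

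Enlarge $K$, and let $E$ and $R$ be as in (M3). Let $x'$ be the class of $f^*E$. Applying $f^*$ to the versal deformation of $E$ gives a map $\mathrm{Spf}\,R\to\widehat{\mathbf M}'_{x'}$. By functoriality it is invariant under $\Aut(E)$. So it factors through a map
\begin{equation}\label{formal}
f_x:\widehat{\mathbf M}_x\to\widehat{\mathbf M}'_{x'}.
\end{equation}

Let $Q_M$ be the reduced preimage of $M_K$ in $Q_K$. A semistable lattice in $E$ gives an integral point $y$ of $Q$, whose orbit in $Q_M$ is closed. Near $y$ the universal family is integral, so $(\pi,f^*)$ defines an analytic map from a neighbourhood of $y$ in $Q_M$ to $\Sigma$. Its completion at $y$ is $(\pi,f_x\circ\pi)$. By Luna's theorem, $\widehat\O_{X,x}\to\widehat\O_{Q_M,y}$ is injective. Hence the graph of $f_x$ over $\widehat X_x$ lies in $\Sigma$, and this is the required section.\qed

\medskip
\paragraph{\textbf{5.2.}} We denote by $F$ the endomorphism of $X$ obtained for $f=\Fr$. It commutes with all the maps of Proposition~5.1.

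\begin{prop}
The endomorphism $F$ is compact.
\end{prop}
\noindent\textit{Proof.} The logarithmic differential of a lift of $\Fr$ is divisible by $p$. So if $E$ is integral, the lattice of $\Fr^*E$ constructed above is stable under $\nabla$ itself, and not only under $\lambda\nabla$. The operators $\lambda\theta_i$ are then topologically nilpotent on $\Fr^*E$. This property is independent of the lattice. It implies that the reduction of a semistable lattice has a nilpotent Higgs field.

Thus $F$ sends every rigid point into $]\N[$. The preimage of $X\,\setminus\,]\N[$ is a compact strictly analytic domain without rigid points, so it is empty. The compact set $F(X)$ therefore lies in $]\N[$.

The set $]\N[$ is open in the projective variety $\overline M^{\,an}_K$. So each of its points has affinoid neighbourhoods $U\Subset V$ inside $]\N[$. Finitely many such $U$ cover $F(X)$. We complete the corresponding $V$ to a finite affinoid covering of $X$.\qed

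\section{Periodic points}

\paragraph{\textbf{6.1.}} Let $E=\bigoplus E_i$, with $E_i$ simple, be a fixed point of $F^m$. Pullback cannot decrease length. Hence each $\Fr^{m*}E_i$ is simple, $\Fr^{m*}$ permutes the isomorphism classes of the $E_i$, and $\Fr^{m*}E\simeq E$. By (I1), $E$ underlies a docile overconvergent $F$-isocrystal on $U_{k_m}$.

Conversely, every convergent connection is integral. Indeed, convergence gives $\|\theta^I\|\leq C_\eta\,\eta^{-|I|}$ for every $\eta<1$. These norms may be computed on the part of a chart lying over $U$, because its special fibre is dense. So the operators $(\lambda\theta)^I$ are uniformly bounded, and any coherent model generates a lattice.

The periodic points of $X$ are therefore exactly the semisimple docile overconvergent isocrystals of rank $n$ that are fixed by a power of $\Fr^*$.

\begin{lem}
The periodic points of $X$ are in bijection with the periodic semisimple docile local systems of rank $n$ on $\overline U$. The bijection preserves irreducibility. It commutes with tensor constructions, and with pullback by morphisms of pairs followed by semisimplification. In particular, it intertwines $F$ and $\Fr^*$.
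\end{lem}
\noindent\textit{Proof.} On either side, an irreducible object fixed by $\Fr^{m*}$ has a Frobenius structure over $k_m$ with determinant of finite order, unique up to a root of unity. By Clifford theory, the objects so obtained are those that remain irreducible over all finite extensions of $k_m$. This condition is preserved by (I2). We obtain a bijection on irreducible periodic objects, independent of $m$, and we extend it additively.

Pullbacks and tensor constructions of companions again have the same Frobenius polynomials. Over a large enough $k_m$, their irreducible constituents are geometrically irreducible, and by (I2) they match in pairs. This proves the compatibilities.\qed

\medskip
\paragraph{\textbf{6.2.}} By Bertini's theorem there are a finite extension $k'$ of $k$ and a smooth complete intersection curve $\mathcal C\subset\Y_{W(k')}$ transversal to $\D$. If $Y$ is a curve, we take $\mathcal C=\Y$. The map of complex fundamental groups induced by $\mathcal C\setminus\D\subset\Y\setminus\D$ is surjective. So restriction to $\mathcal C$ preserves simplicity, is injective on isomorphism classes, and is injective on $H^1_{dR}$. It commutes with $\Fr^{m*}$ when $k'\subset k_m$.

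\begin{lem}
Every fixed point of an iterate of $F$ on $X$ is positive.
\end{lem}
\noindent\textit{Proof.} Let $x=E$ be fixed by $F^m$. We may replace $m$ by a multiple, so we assume that $k'\subset k_m$ and that each simple summand of $E$ is fixed. Choose $\varphi:\Fr^{m*}E\simeq E$ such that each simple summand of $E|_{\mathcal C}$ has determinant of finite order. By (I3), $\End(E)|_{\mathcal C}$ is pure of weight $0$. The Frobenius eigenvalues on $H^1_{dR}(\End\,E)\subset H^1_{dR}(\mathcal C,\End\,E)$ therefore have absolute value at least $q^{m/2}$.

The pair $(\Fr^{m*},\varphi)$ acts on the deformation functor of $E$, and its action on the tangent space is this Frobenius. By versality it lifts to an endomorphism $\Phi$ of the hull $R$. On $R^{\Aut(E)}=\widehat\O_{\mathbf M,x}$, the map $\Phi$ restricts to the map (\ref{formal}) for $f=\Fr^m$. It therefore induces $F^{m*}$ on the quotient $\widehat\O_{X,x}$.

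By Chevalley's lemma, for large $j$ the ideal $\m_R^j\cap R^{\Aut(E)}$ lies in the square of the maximal ideal of $R^{\Aut(E)}$. So $\m_x/\m_x^2$ is a subquotient of $\m_R/\m_R^j$, compatibly with $\Phi$. The eigenvalues of $\Phi$ on $\m_R/\m_R^j$ are nonempty products of Frobenius eigenvalues on $H^1_{dR}(\End\,E)$. They all have absolute value greater than $1$.\qed

\medskip

The next bound uses the orthogonality of Frobenius traces, as in \cite{FKM}.

\begin{lem}
The number of fixed points of $F^m$ on $X$ is at most $c^m$, for some constant $c$.
\end{lem}
\noindent\textit{Proof.} Each simple summand of a fixed point of $F^m$ is fixed by $\Fr^{n!m*}$. By restriction to $\mathcal C$, it is thus enough to bound the number of simple connections of a given rank $s\le n$ on $\mathcal C$ that are fixed by $\Fr^{m*}$, for $k'\subset k_m$.

Give each of them a Frobenius structure of weight $0$. Let $C^\circ$ be a fixed affine open subset of $\mathcal C_{k'}\setminus D$ with negative Euler characteristic $-e$. Put $h=es^2+1$ and $q_m=q^m$. Let $b(E,E')$ be the coefficient of $t^h$ in $L(C^\circ_{k_m},E\otimes E'^\vee,t)$.

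If $E\not\simeq E'$, then by (I3) this $L$-function is a polynomial of degree $h-1$, so $b(E,E')=0$. If $E=E'$, it equals $g(t)/(1-q_mt)$, where $\deg g=h$ and the reciprocal roots of $g$ have weight at most $1$. Then $b(E,E)=q_m^h\,g(1/q_m)\neq0$. So the number of connections is the rank of the matrix $b$.

Now expand each Euler factor by the Cauchy identity. This writes $b$ as a sum of matrices of rank at most one, indexed by the assignments of a partition $\mu_y$ to each closed point $y$ of $C^\circ_{k_m}$ such that $\sum|\mu_y|\deg y=h$. There are $O(q_m^h)$ such assignments.\qed

\medskip
\paragraph{\textbf{6.3.}} We prove Theorem~3.2. Let $Z\subset Z_0$ be the Zariski closure of the set of periodic points of $Z_0$, with its reduced structure. Then $F(Z)\subset Z$, and $Z$ has the same periodic points as $Z_0$. The Segre embedding gives an immersion of $Z$ into a projective space.

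The restriction of $F$ to $Z$ is compact by Proposition~5.2. Cotangent spaces of $Z$ are quotients of those of $\mathbf X$, so all fixed points of iterates are positive by Lemma~6.2.

Let $N_m$ be the number of fixed points of $F^m$, and put $\zeta(t)=\exp\sum N_mt^m/m$. This series is the product of the factors $(1-t^{|\gamma|})^{-1}$ over the periodic orbits $\gamma$, so it has integer coefficients. It has a positive complex radius of convergence by Lemma~6.3. It is $p$-adically meromorphic by Theorem~3.3. The Borel--Dwork criterion \cite{Dw} shows that it is rational. By Fatou's lemma, it is a quotient of two polynomials in $1+t\Z[t]$. Its logarithmic derivative gives the Lefschetz formula.\qed

\medskip
\paragraph{\textbf{6.4.}} We prove Theorem~3.1. The Godeaux--Serre construction, with Poonen's Bertini theorem \cite{Po}, gives a smooth complete intersection surface $S$ over $k$ on which $\Gamma$ acts freely. This surface is geometrically simply connected, and it lifts to $W$ if we forget the action. Replacing $(Y,D)$ by $(Y\times S,D\times S)$ does not change $\mathcal L_n$. So we may assume that $\Gamma$ acts freely on $Y$.

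By \cite{Po} again, there is a smooth complete intersection curve $C\subset Y/\Gamma$ over $k$ that is transversal to $D/\Gamma$. Let $C'\subset Y$ be its preimage. With their induced boundary divisors, $C$ and $C'$ are liftable pairs. Write $C^\circ$ and $C'^\circ$ for their interiors.

By the tame Lefschetz theorem (\cite[Appendix C]{Dr2}, \cite{EKi}), the map $\pi_1^t(\overline C{}'^\circ)\to\pi_1^t(\overline U)$ is surjective. These two groups are normal subgroups, with quotient $\Gamma$, of $\pi_1^t(\overline C{}^\circ)$ and $\pi_1^t(\overline U/\Gamma)$ respectively. So $\pi_1^t(\overline C{}^\circ)\to\pi_1^t(\overline U/\Gamma)$ is also surjective, and it has the same kernel.

It follows that restriction identifies $\mathcal L_n$ with the set of pairs $(\sigma,L)$ such that
\begin{enumerate}
\item[i)] $\sigma$ is an irreducible docile local system of rank $n$ on $\overline C{}^\circ$,
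\item[ii)] $L$ is a semisimple docile local system of rank $n$ on $\overline U$,
\item[iii)] $\sigma$ and $L$ have isomorphic pullbacks to $\overline C{}'^\circ$.
\end{enumerate}
The pullbacks in iii) are semisimple. The identification commutes with Frobenius, and $H^0(\overline U,V(L))^\Gamma=H^0(\overline C{}^\circ,V(\sigma))$ for every representation $V$ of $GL_n$.

Choose lifts of $C$ and $C'$. Using the maps of Proposition~5.1, form the closed analytic subspace
$$Z_0=X_n(C)\times_{X_n(C')}X_n(Y)\ \subset\ X_n(C)\times X_n(Y).$$
Let $Z_1\subset Z_0$ be the closed subset where the first component is reducible. By Lemma~6.1, the periodic elements of $\mathcal L_n$ correspond, compatibly with Frobenius, to the periodic points of $Z_0\setminus Z_1$. Applying Theorem~3.2 to $Z_0$ and $Z_1$ and subtracting proves the first assertion.

For the second assertion, the condition $\dim H^0_{dR}(V(\sigma))\geq d$ on a semisimple connection is closed in $X_n(C)$. Indeed, it defines a closed invariant subset of the parameter scheme, and semisimplification can only increase this dimension. By Lemma~6.1, it corresponds on periodic points to the same condition for local systems, which is invariant under Frobenius. We intersect $Z_0$ and $Z_1$ with such subsets, apply Theorem~3.2, and conclude by inclusion and exclusion.\qed

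\section{Conjectures}

\paragraph{\textbf{7.1.}} The argument of Section~4 uses weights only at individual fixed points, and it does not control the complex absolute values of the $\beta_i$. Deligne's conjectures for curves suggest the following statements, which we do not prove.

\begin{conj}
i) The numbers $\beta_i$ in Theorem~3.1 are $q$-Weil integers.

ii) Suppose that $\Gamma=1$ and that $(Y,D)$ is the reduction of a fixed pair over a number field at a sufficiently large prime. Then $\sum a_i$ is the Euler characteristic of the moduli space of irreducible complex local systems of rank $n$ that are unipotent at infinity.

iii) Theorem~3.1 holds for $p=2$, and without the lifting hypothesis.
\end{conj}

\paragraph{\textbf{7.2.}} For a smooth projective $Y$ that does not lift, and $p>2$, Theorem~3.2 reduces iii) to a statement about a single curve. Let $C\subset Y$ be a smooth complete intersection curve. It would suffice to find a closed analytic subset of $X_n(C)$ whose irreducible periodic points are exactly the isocrystals that extend to $Y$.

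\end{document}
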